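\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bL}{{\bf L}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\adeg}{\mathop{\widehat{\rm deg}}}
\newcommand{\ach}{\widehat{\rm ch}}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\mumax}{\mu_{\max}}

\title{Heights and Finite Monodromy\\ of Unitary Fontaine Modules}
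\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Given a unitary flat bundle obtained by integrating repeatedly along
curves with unitary coefficients, we show that its fibres are
semistable in the sense of Arakelov geometry, up to an error which is
logarithmic in the height. We deduce that a direct factor of the
Gauss--Manin connection of such an integral has finite monodromy as
soon as its solutions have integral Taylor coefficients. This proves
new cases of the integral form of the $p$-curvature conjecture, with no
hypothesis on the Galois conjugates of the monodromy.
\end{abstract}
\tableofcontents

\section*{Introduction}

Let $Y\to S$ be a smooth projective morphism of smooth varieties over
$\Qb\subset\bC$, and let $H$ be one of its de Rham cohomology sheaves.
For almost all $p$, the reduction of $H$ is a Fontaine module in the
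sense of Ogus and Vologodsky \cite[\S4.6]{ov}. This means that the
inverse Cartier transform recovers the Gauss--Manin connection from the
Kodaira--Spencer field:
\begin{equation}\label{font.e}
C^{-1}(\mathrm{Gr}_F H,\kappa)\cong(H,\nabla).
\end{equation}
Hence the $p$-curvatures of $H$ can vanish only if $\kappa$ does. In
that case the monodromy is unitary, and since it preserves a lattice it
is finite. This is the theorem of Katz \cite{ka}: Grothendieck's
$p$-curvature conjecture holds for $H$.

The argument fails for a direct factor $V$ of $H$. The monodromy of $V$
is defined over a ring of algebraic integers, and one needs all of its
Galois conjugates to be unitary. The isomorphism (\ref{font.e}) permutes
the factors of $H$, and so does the Galois group of the coefficients,
but these two permutations are not known to agree. Andr\'e \cite{an}
proves the conjecture for $V$ under a connectedness hypothesis on a
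motivic Galois group. Esnault and Groechenig \cite{eg} prove it for
local systems which can be singled out by numerical invariants, and they
record the general case as open. It is open even if one replaces the
vanishing of the $p$-curvatures by the stronger assumption that the
Taylor coefficients of all solutions are integral away from finitely
many primes. This \emph{integral form} of the conjecture was studied by
Esnault and Kisin \cite{ek}, who prove it when $V$ underlies a
$\bZ$-variation of Hodge structure. It is also a special case of the
conjectures of Andr\'e--Christol and Lam--Litt \cite{ll}.

In this paper we approach the integral form by means of heights, and
the conjugates of the monodromy play no role. Consider a sequence of
families of curves
$$X_n\longrightarrow X_{n-1}\longrightarrow\cdots\longrightarrow X_0=S$$
with an irreducible flat bundle $E_i$ on each $X_i$. Suppose that $E_n$
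has finite monodromy, that each $E_{i-1}$ is a subquotient of the first
relative de Rham cohomology of $E_i$, and that $E_1,\dots,E_{n-1}$ are
unitary. We then say that $V:=E_0$ \emph{arises from a unitary tower}.
Unitarity is required only for the given complex coefficients. The
Galois conjugates of $V$ may have as many as $n+1$ Hodge types, and no
degeneration or special fibre is assumed. Our main result,
Theorem~\ref{main.t}, is the following:
\begin{quote}
\emph{If $V$ arises from a unitary tower and has infinite monodromy,
then the primes $p$ which occur in the denominators of the Taylor
coefficients of a fundamental solution satisfy
$\sum(\log p)/p=\infty$.}
\end{quote}
In particular the integral form of the conjecture holds for $V$. When
$n=1$ the bundle $V$ comes from an abelian scheme, and this case is
covered by \cite{an}. The case $n=2$ includes every factor of the
differential system of a double integral
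$\iint F(x,y;s)^{1/d}\,dx\,dy$, where $F$ has degree at most $d$ in $y$.

The proof compares two estimates for the largest slope $\mumax(V_x)$ of
the hermitian lattice $V_x$ at an algebraic point $x$ of height $h(x)$.
The first is an arithmetic analog of Fujita's semipositivity theorem: if
$V$ is unitary and arises from a unitary tower, then
\begin{equation}\label{log.e}
\mumax(V_x)=O(\log h(x)).
\end{equation}
The second holds for a factor $V$ of \emph{any} Gauss--Manin connection
on a curve: if the solutions are integral and the monodromy is infinite,
then $\mumax(V_x)$ is not $o(\sqrt{h(x)})$. Slope estimates for the Lie
algebras of abelian varieties are familiar from transcendence theory,
where they depend on the exponential map; see for example \cite{bo}. No
algebraic group is available in our setting, and we use the arithmetic
Bogomolov inequality in its place.

Section \ref{heights.s} contains two inequalities on curves.
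Proposition~\ref{zhang.p} bounds the arithmetic second Chern class of a
flat bundle in terms of the slopes of its fibres.
Proposition~\ref{van.p} says that when this class is small, $H^1$ has no
short vectors. It is a version with coefficients and with a small
parabolic weight of Soul\'e's vanishing theorem \cite{so}, whose proof
goes back to Mumford.

The first of these inequalities requires models whose reductions are
nef, and by (\ref{font.e}) the obvious models can be destabilized by
Frobenius. In section \ref{ht.s} we replace them by lattices coming from
the Hodge--Tate comparison. The relation between nef models and $p$-adic
local systems is due to Deninger--Werner, Faltings and W\"urthen
\cite{dw,fa,wu}. What we need in addition is that the change of lattice
at $p$ has size $O((\log p)/p)$, and this is
Proposition~\ref{ht.p}.

Section \ref{direct.s} shows in Theorem~\ref{direct.t} that the estimate
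(\ref{log.e}) is preserved by integration along curves. Section
\ref{appl.s} contains the second estimate, Theorem~\ref{finite.t}, and
the applications. We do not prove the conjecture for all factors of
Gauss--Manin connections, and our method needs integrality, not just the
vanishing of the $p$-curvatures. For a general factor we obtain only
Corollary~\ref{equiv.c}, which shows that the integral form is
equivalent to a weak version of (\ref{log.e}).

\section{Heights of flat bundles}\label{heights.s}
\subsection{Slopes}

Varieties and flat bundles are defined over $\Qb\subset\bC$, and flat
bundles have regular singularities. A flat bundle is \emph{unitary} if
its complex monodromy is. The source of an alteration is always taken to
be smooth. We descend the objects at hand to a totally imaginary number
field $K$, which we enlarge freely. Arithmetic degrees and intersection
numbers are divided by $[K:{\bf Q}]$, and $|p|_v=p^{-1}$ if $v$ divides
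$p$. We refer to \cite{bgs} for heights.

Let $E$ be a vector bundle on a smooth projective variety $X$. Choose a
projective model of $X$ over $\cO_K$, a vector bundle $\cE$ on it which
extends $E$, and smooth hermitian metrics at the complex places. For
$x\in X(\Qb)$ the fibre $E_x$ is then a hermitian lattice over a ring of
integers. It has an arithmetic degree $\adeg E_x$, a slope $\mu(E_x)$,
and a maximal slope $\mumax(E_x)$. Other choices change these by bounded
functions of $x$. By a \emph{line} in such a lattice $M$ we mean a line
defined over $\Qb$, with the induced norms. The absolute Siegel lemma
\cite{rt,zh} says that if $M$ has rank $r$, it contains independent
lines $\ell_1,\dots,\ell_r$ with
\begin{equation}\label{siegel.e}
\textstyle\sum_i\adeg\ell_i\ \ge\ \adeg M-O_r(1).
\end{equation}
We write $h$ for an ample height on $X$, replaced by $\max(h,2)$.

\begin{definition}
A vector bundle $E$ on $X$ has \emph{logarithmic slopes} if
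$\mumax(E_x)=O(\log h(x))$ for $x\in X(\Qb)$.
\end{definition}

This property passes to pullbacks, direct sums and direct factors. If
$E$ has rank $r$ and $\det E$ has finite order, then $\adeg E_x$ is
bounded, and
\begin{equation}\label{dual.e}
\mumax(E_x^\vee)\le(r-1)\mumax(E_x)+O(1).
\end{equation}
In this case the property also passes to the dual.

A unitary flat bundle on $X$ is polystable with vanishing Chern classes.
This condition is algebraic, so by the theorems of
Narasimhan--Seshadri and Uhlenbeck--Yau the bundle carries a flat metric
at every complex place of $K$. We shall always use such metrics.

\subsection{Two inequalities on curves}

Let $C$ be a smooth projective curve, and let $Q$ be a polystable bundle
of rank $r$ on $C$ with trivial determinant.

\begin{definition}
A \emph{flat model} of $Q$ consists of a finite cover $C'\to C$, a
regular projective model $\cC'$ of $C'$, and a hermitian vector bundle
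$\cQ$ on $\cC'$ extending the pullback of $Q$. We require that the
metrics come from flat metrics on $Q$, and that $\det\cQ$ have degree
zero on every vertical curve.
\end{definition}

By Zariski's lemma, $\hat c_1(\cQ)$ is then rationally a pullback from
$\mathrm{Spec}\,\cO_K$. Hence the slope of $\cQ_z$ does not depend on
$z\in C'(\Qb)$, and we denote it by $\mu(\cQ)$. We divide intersection
numbers on $\cC'$ by the degree of $C'\to C$, and put
$$c(\cQ):=\adeg\hat c_2(\cQ).$$
This number is unchanged by further pullback. It is also unchanged if
the metrics are multiplied by a constant, so in the following two proofs
we may assume that $\hat c_1(\cQ)$ is numerically trivial.

\begin{proposition}\label{zhang.p}
Let $\cA$ be a nef hermitian line bundle on a model of $C$, of degree
$a$ on $C$. Let $\epsilon>0$ be rational and let $M\ge0$. Suppose that
$\cQ\otimes\cA^\epsilon$ is nef on every closed fibre, and that for
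every $z\in C'(\Qb)$, each rank one quotient of $\cQ_z$ has degree at
least $\mu(\cQ)-M-\epsilon h_\cA(z)$. Then
$$c(\cQ)\le\gamma_r\bigl(\epsilon a(M+1)+\epsilon^2\cA^2\bigr),$$
where $\gamma_r$ depends only on $r$.
\end{proposition}

\begin{proof}
Let $\xi$ be the arithmetic class of $\cO(1)$ on the bundle of rank one
quotients of $\cQ$, and let $B$ be the sum of $\epsilon\hat c_1(\cA)$
and a constant class of degree $M$. Since the metrics of $\cQ$ are flat,
$\xi+B$ has semipositive curvature. By hypothesis it is nonnegative on
all vertical and horizontal curves. Hence $(\xi+B)^{r+1}\ge0$ by
\cite{zh}.

The direct images of the powers of $\xi$ are the arithmetic Segre
classes of $\cQ$, up to universal polynomials in its Chern forms
\cite{mou}. The Chern forms of positive degree vanish, so
$\xi^{r+1}=-c(\cQ)$ and $\xi^rB=s_r\epsilon a$, where $s_r$ is a
constant. We also have $\xi^{r-1}B^2=\epsilon^2\cA^2+2\epsilon aM$ and
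$B^3=0$. Expanding $(\xi+B)^{r+1}$ gives the result.
\end{proof}

Now fix a point $\sigma\in C(K)$. Let $D$ be an effective Cartier
divisor on a model of $C$ whose generic fibre is $\sigma$. Choose smooth
metrics on $\cO(D)$, and let $1_D$ be its canonical section. We may
assume that $\cC'$ dominates this model. Let $\ell$ be a hermitian line
bundle on $\mathrm{Spec}\,\cO_K$, and let
$$e\in H^1\bigl(\cC',\cQ(-D)\otimes\ell^{-1}\bigr)$$
be a class whose restriction to $C'$ comes from a \emph{nonzero} class
on $C$. At each complex place, represent the latter by a smooth
$(0,1)$-form $\beta$ with values in $Q(-\sigma)\otimes\ell^{-1}$. For
$0<t\le1$, let $B_t$ be the average over the complex places of
$$\int_C|\beta|^2\,\|1_D\|^{-2t},$$
where $|\beta|$ is measured in $Q\otimes\ell^{-1}$.

\begin{proposition}\label{van.p}
Suppose that $Q$ is stable and that $1/t$ is a positive integer. Then
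$$\adeg\ell-\mu(\cQ)\ \le\ \frac t2\,|D^2|+\frac2t\bigl(c(\cQ)+\gamma B_t\bigr),$$
where $\gamma$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $k:=1/t$. By extracting $k$th roots of local equations of $D$, we
may assume that $tD$ is a Cartier divisor on $\cC'$. We may also assume
that $\phi\colon C'\to C$ is Galois. Give $N:=\cO(tD)\otimes\ell$ the
induced metrics. The image of $e$ in $H^1(\cC',\cQ\otimes N^{-1})$
defines an extension
\begin{equation}\label{ext.e}
0\to\cQ\otimes N^{-1}\to\cG\to\cO\to0 .
\end{equation}

Let us check that $\cG$ is semistable on $C'$. The class on $C$
corresponds to an extension $G$ of $\cO$ by $Q$, together with a line
$y\subset G_\sigma$ complementary to $Q_\sigma$. The generic fibre of
$\cG$ is the subsheaf of $\phi^*G$ whose sections lie in $y$ along
$t\phi^*\sigma$. Dividing degrees by $\deg\phi$, we find that its slope
is $-tr/(r+1)$. Its maximal destabilizing subsheaf is Galois invariant,
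and is therefore the intersection of $\cG$ with $\phi^*G_1$ for a
subbundle $G_1$ of $G$. Suppose that $G_1$ has rank $\rho\le r$. Since
$G$ is semistable, $\deg G_1\le0$. If $G_1$ does not contain $y$, the
intersection has degree $\deg G_1-t\rho\le-t\rho$. If $G_1$ contains
$y$, then $\deg G_1\le-1$. Indeed, otherwise the stability of $Q$ would
make $G_1$ a splitting of $G$ passing through $y$, and the class would
vanish. So in this case the intersection has degree
$\deg G_1-t(\rho-1)\le-t\rho$. In both cases its slope is at most $-t$,
which proves the semistability.

The form $\beta$ is the $\bar\partial$ of a smooth splitting of
(\ref{ext.e}). Give $\cG$ the metric for which this splitting is
orthogonal. The second fundamental form then has norm
$|\beta|\,\|1_D\|^{-t}$. The Bott--Chern form of (\ref{ext.e}) for
$\mathrm{ch}_2$ is a constant multiple of the square of this norm, as in
\cite{so}. Hence
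$$\ach_2(\cG)\ge-c(\cQ)+\tfrac r2N^2-\gamma B_t,\qquad
\hat c_1(\cG)^2=r^2N^2 .$$
The arithmetic Bogomolov inequality of Miyaoka, Moriwaki and Soul\'e
\cite{mo,so} states that
$2\,\mathrm{rk}(\cG)\,\ach_2(\cG)\le\hat c_1(\cG)^2$ for every hermitian
bundle on a regular arithmetic surface whose geometric generic fibre is
semistable. It shows that $c(\cQ)\ge0$ and that
$$rN^2\le2(r+1)\bigl(c(\cQ)+\gamma B_t\bigr).$$
Since $N^2=t^2D^2+2t\adeg\ell$, the proposition follows.
\end{proof}

\section{Unitary factors of Gauss--Manin connections}\label{ht.s}
\subsection{Bundles of Fujita type}

We call a flat bundle \emph{geometric} if, after pullback to an
alteration and restriction to a dense open set, it is a sum of direct
factors of Gauss--Manin connections of smooth projective morphisms. We
recall some facts about such bundles from \cite{de71,de87}. Their local
monodromy is quasi-unipotent, their determinants have finite order, and
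the identity components of their algebraic monodromy groups are
semisimple. An irreducible factor of a Gauss--Manin connection underlies
a polarizable complex variation of Hodge structure, and it can be
realized as a direct factor compatibly with the Hodge filtrations. It is
unitary if and only if it has a single Hodge type. A unitary geometric
bundle has finite local monodromy, so after an alteration it extends to
a flat bundle on a smooth projective variety.

\begin{definition}\label{fuj.d}
A unitary flat bundle on a smooth projective variety is \emph{of Fujita
type} if, after pullback to an alteration $X$, each of its irreducible
factors $E$ has the following property. There exist a smooth projective
variety $Y$, a surjective morphism $g\colon Y\to X$ of some relative
dimension $n$, and a form
$$\omega\in H^0(Y,\Omega^n_Y\otimes g^*E^\vee)$$
whose restriction to the general fibre of $g$ is not zero.
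\end{definition}

A holomorphic form with unitary coefficients is closed. Thus $\omega$
defines a horizontal map $E\to R^ng_*\Omega^\bullet_{Y/X}$ over the
smooth locus of $g$. This map is injective because $E$ is irreducible,
and its image lies in $F^n$. In particular, bundles of Fujita type are
geometric. Taking products of forms on fibre products shows that they
are stable under tensor products. They are also stable under duals,
because $E^\vee\cong\Lambda^{r-1}E\otimes(\det E)^{-1}$ and $\det E$ has
finite order. The next lemma shows that they are stable under arbitrary
pullbacks.

\begin{lemma}\label{limit.l}
Let $g$, $E$ and $\omega$ be as in Definition~\ref{fuj.d}, and let
$T\subseteq X$ be a subvariety. There exist an alteration $T'\to T$ and
finitely many smooth projective varieties $Y_i$, surjective of relative
dimension $n$ over $T'$ and mapping to $Y$ over $X$, such that the map
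$$E_t\longrightarrow\bigoplus_iH^0(Y_{i,t},\Omega^n)$$
defined by $\omega$ is injective for $t$ in a dense open subset of $T'$.
\end{lemma}

\begin{proof}
The metric of $E$ turns $\omega\wedge\overline\omega$ into a closed form
with values in the hermitian forms on $g^*E$. Its integrals over the
smooth fibres define, up to a constant, a horizontal positive definite
form on $E$, and this form extends to all of $X$. Let $Z$ be the closure
of the graph of $x\mapsto[Y_x]$ in the product of $X$ with the Chow
variety of $Y$. The map $Z\to X$ is surjective, and by continuity the
integral over each cycle of $Z$ is positive definite. Choose a
subvariety of $Z$ which is generically finite over $T$. After a base
change, take for the $Y_i$ resolutions of the components of the
corresponding family of cycles.
\end{proof}

\subsection{Hodge--Tate lattices}

\begin{proposition}\label{ht.p}
Let $E$ be a geometric unitary bundle on a smooth projective variety
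$X$. After replacing $X$ by an alteration, the following statements hold
for any model $\cE$ of $E$ and any ample line bundle $\cA$ on the model
of $X$.
\begin{enumerate}
\item For every prime $p$ there is a number $d_p$ with the following
property. Let $C\to X$ be a morphism from a smooth projective curve and
let $k\ge1$. Then the pullback of $E$ to some finite cover of $C$ has,
at each place above $p$, a model whose reduction modulo $p^k$ is
generated by global sections, and whose norms differ from those of $\cE$
by a factor of at most $e^{d_p}$.
\item If $E$ is of Fujita type, there is an integer $c$ such that for
almost all $p$ one can take $d_p\le c(\log p)/p$, and
$\cE\otimes\cA^{c/p}$ is nef on the fibres above $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements persist under pullback, so we may treat the irreducible
factors one at a time. By semistable reduction \cite{alt}, we may assume
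that $g\colon Y\to X$ is semistable, and smooth over the complement
$X^\circ$ of a normal crossings divisor. We may also assume that $E$,
with a filtration having one step, is a direct factor of the filtered
logarithmic de Rham cohomology $H$ of $g$ in some degree $i$. In case
(2) we take $i$ to be the relative dimension $n$ and $E\subseteq F^nH$.

Let $\bL$ be the quotient of $R^ig_*\bZ_p$ by its torsion, regarded as a
local system on the pro-Kummer \'etale site of $X_{\bC_p}$. We use the
logarithmic comparison theorem of \cite{dllz}, which extends
\cite{sch}. In graded form it says that $\bL$ and $\mathrm{Gr}_FH$
become isomorphic, compatibly with the Higgs fields, after tensoring
with the period sheaf $\cO\bC_{\log}$. This sheaf is locally a
polynomial algebra over $\hat\cO$, and $\hat\cO$ is the kernel of its
Higgs field. Since $(E,0)$ is a quotient of $(\mathrm{Gr}_FH,\kappa)$,
we obtain a surjection
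$$\alpha\colon\bL\otimes\hat\cO\longrightarrow E\otimes\hat\cO .$$
Define a norm on each fibre $E_z$ by taking
$\alpha(\bL_z\otimes\cO_{\bC_p})$ as its unit ball.

Cover $X_{\bC_p}$ by finitely many affinoids $U$ on which $E$ is free
and which have logarithmic toric charts given by rational functions
defined over $\Qb$. Let $X_m$ be the finite cover of $X$ obtained by
trivializing $\bL/p^m$ and extracting the roots of order $m!$ of all
these functions. Over each $U$, the tower formed from $\bL$ and the
chart of $U$ is log affinoid perfectoid \cite{dllz2}. The functions from
its finite levels are therefore dense in $\hat\cO$. So for large $m$ we
can approximate the matrix of $\alpha$ by a matrix $\alpha_U$ of
functions on $X_m\times_XU$, defined over a finite extension of
${\bf Q}_p$, with an error lying in $p^k$ times the unit ball. The
columns of the $\alpha_U$ generate the unit balls at all points. Modulo
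$p^k$ they glue to global sections, because $\bL/p^k$ is constant on
$X_m$.

By quasi-compactness, the new norms differ from those of $\cE$ by a
bounded factor $e^{d_p}$, and they do not depend on $k$. Now pull back
to a finite cover of $C$ which lifts to $X_m$. By Raynaud's theory of
formal models, the lattice generated by the $\alpha_U$ is a vector
bundle on a sufficiently fine normal model of this curve, and the
sections modulo $p^k$ are defined there. Formal models of projective
curves are algebraic. This proves (1).

The models just constructed are nef on the closed fibre and have degree
zero. So their determinants have degree zero on every vertical curve. For
almost all $p$ the same is true of $\det\cE$, which has finite order. By
Zariski's lemma, the ratio of the two norms on $\det E$ is then constant
along every curve, and hence constant on $X$.

Suppose now that we are in case (2). Let $p$ be so large that everything
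has good reduction, the Hodge sheaves are locally free, the Hodge
spectral sequence degenerates, and $\cE$ is a direct factor of the model
of $F^nH$. Let $z$ be a point which reduces into $X^\circ$. Then
$\alpha_z$ is the composite of the edge map
$$H^n(Y_z,\bZ_p)\otimes\bC_p\longrightarrow H^0(Y_z,\Omega^n)$$
of the Hodge--Tate spectral sequence with the projection to $E_z$; see
\cite[\S2.2]{cs}. By \cite[Theorem 8.3]{bms}, the complex
$L\eta_{\zeta_p-1}R\nu_*\hat\cO^+$ on the smooth model of $Y_z$ has
cohomology sheaves $\Omega^j\{-j\}$. The resulting spectral sequence
degenerates, since it does so rationally and its terms have no torsion.
This complex agrees with $R\nu_*\hat\cO^+$ up to a power of $\zeta_p-1$
which depends only on $n$. The same is true of the twists $\{-n\}$ and
$(-n)$, and of $H^n(Y_z,\hat\cO^+)$ and
$H^n(Y_z,\bZ_p)\otimes\cO_{\bC_p}$ \cite[Theorem 5.1]{sch}. Thus the
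unit ball at $z$ lies between $\lambda\cE_z$ and $\lambda^{-1}\cE_z$,
where $\lambda=(\zeta_p-1)^b$ and $b$ depends only on $n$.

The upper bound extends to all points $z$. To see this, take for $U$ the
tube of a small affine open subset of the closed fibre. The supremum of
a function on a finite cover of $U$ is determined by the suprema of the
coefficients of its characteristic polynomial, and these are attained at
points which reduce into $X^\circ$. Apply this to the entries of
$\alpha_U$. Since the ratio of the norms on $\det E$ is constant, the
unit ball at every $z$ then contains $\lambda^{2r-1}\cE_z$, where $r$ is
the rank of $E$. This gives the bound for $d_p$.

Finally, the conjugate spectral sequence of $g$ modulo $p$ also
degenerates \cite{ka,il}. Its edge map is a surjection from $H$ onto the
Frobenius pullback of $F^nH$, and hence onto the Frobenius pullback of
$\cE$. Choose $c$ so that the model of $H$ twisted by $\cA^c$ is
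generated by global sections. Then $\cE\otimes\cA^{c/p}$ is nef modulo
$p$.
\end{proof}

\begin{remark}\label{models.r}
A model as in (1) is free modulo $p^k$. Indeed, choose $r$ global
sections which form a basis at one point. Their determinant is a section
of a line bundle of degree zero on each component of the connected
closed fibre, so it vanishes nowhere. Statement (1) passes to quotients
of degree zero of $E|_C$, with the quotient norms. Models at finitely
many places can be glued to $\cE$ at the other places, since they are
obtained from $\cE$ by modifications along closed fibres.
\end{remark}

\section{Direct images}\label{direct.s}
\subsection{Arithmetic semipositivity}

In this section $\pi\colon X\to S$ is a surjective morphism of smooth
projective varieties whose general fibre $C_x$ is a connected curve.

\begin{proposition}\label{generic.p}
Let $E$ be a bundle of Fujita type on $X$ with logarithmic slopes. Let
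$W$ be a vector bundle on $S$, and let
$a\in H^1(X,E\otimes\pi^*W^\vee)$. Then for $x$ in a dense open subset
of $S$, every line in $W_x$ which is not killed by
$$a_x\colon W_x\longrightarrow H^1(C_x,E)$$
has degree at most $O(\log h(x))$.
\end{proposition}

\begin{proof}
Pullback to a finite cover of a curve is injective on cohomology. So we
may replace $X$ and $S$ by alterations, and $E$ by its irreducible
factors. We may thus assume that $\pi$ has a section and that the
algebraic monodromy group $G$ of $E$ is connected and acts irreducibly.
The monodromy group of $C_x$ is normal in $G$, so its commutant is a
matrix algebra. These commutants form a flat bundle of algebras of some
degree $m$ on $S$. An alteration kills its class in $H^2(S,\mu_m)$, and
the bundle of algebras then becomes $\End U$ for a unitary $U$ with
trivial determinant. We find that
$$E\cong E_1\otimes\pi^*U,$$
where $E_1$ is unitary and remains irreducible on every finite cover of
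$C_x$. After further alterations, $\det E_1$ is trivial,
Proposition~\ref{ht.p} applies to $E$, and $\pi$ is smooth along a
section $\sigma$ \cite{dj}. We have
$$\mumax(E_{1,z})+\mumax(U_{\pi(z)})\le\mumax(E_z)+O(1),$$
and both terms on the left are bounded below. Hence $E_1$, $U$ and their
duals have logarithmic slopes.

Fix models of all these data, an arithmetically ample hermitian line
bundle $\cA$ on the model of $X$, and an effective Cartier divisor $D$
extending $\sigma$, with $\|1_D\|\le1$. We restrict $x$ to the open set
over which $\pi$ is smooth. By the arithmetic B\'ezout theorem
\cite{bgs}, the numbers $\cA^2$ and $|D^2|$ on the closure of $C_x$ are
$O(h(x))$.

\begin{claim}\label{main.cl}
Let $W'$ be a vector bundle on $S$, and let
$b\in H^1(X,E_1(-\sigma)\otimes\pi^*W'^\vee)$. Then every line
$\ell\subseteq W'_x$ with nonzero image in $H^1(C_x,E_1(-\sigma))$ has
degree at most $O(\log h(x))$.
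\end{claim}

Write $h:=\lceil h(x)\rceil$ and $\epsilon:=1/h$. The implied constants
below do not depend on $x$ or $\ell$. The bundle $Q:=E_1|_{C_x}$ is
stable. At each finite place it is a quotient of $E|_{C_x}$, by means of
a linear form of norm one on $U_x$. Let $\cQ$ be the flat model of $Q$
given by Proposition~\ref{ht.p}(1) and Remark~\ref{models.r} at the
primes $p\le ch$ and at a fixed finite set of exceptional primes, and by
the fixed model of $E_1$ at all other primes. Its total distance from
the fixed model is at most
$$\Delta:=\sum_{p\le ch}d_p+O(1)=O(\log h).$$
By Proposition~\ref{ht.p}(2), $\cQ\otimes\cA^\epsilon$ is nef on every
closed fibre. Every rank one quotient of $\cQ_z$ has degree at least
$\mu(\cQ)-2\Delta-O(\log h(z))$. For each constant $C$, the maximum of
$C\log u-\epsilon u$ for $u\ge2$ is at most $O(\log h)$. So
Proposition~\ref{zhang.p} applies with $M=O(\log h)$, and gives
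\begin{equation}\label{small.e}
c(\cQ)=O\bigl((\log h)/h\bigr).
\end{equation}

A multiple of $b$ extends to the model of $X$. Shrink the lattice of
$\ell$, at a cost of $\Delta+O(1)$ in its degree, so that $b$ defines a
class $e$ in $H^1(\cQ(-D)\otimes\ell^{-1})$. Represent $b$ by fixed
smooth forms on $X$. Since the volume of $C_x$ is constant, the
integrals $B_t\le B_1$ are bounded. Now multiply the metrics of $\ell$
by $h$. This costs $\log h$ in the degree and makes $B_t=O(h^{-2})$.
Proposition~\ref{van.p} with $t=1/h$, together with (\ref{small.e}),
shows that the degree of the modified line is at most
$\mu(\cQ)+O(\log h)$. Since $\mu(\cQ)\le\Delta+O(1)$, the claim is
proved.

Let us return to the proposition. Put $W_1:=W\otimes U^\vee$, and regard
$a$ as the class of an extension
$$0\to E_1\to F\to\pi^*W_1\to0 .$$
By (\ref{siegel.e}), $U_x^\vee$ is spanned by lines of degree at least
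$-O(\log h(x))$. So it is enough to bound the degree of a line
$\ell\subseteq W_{1,x}$ with nonzero image in $H^1(C_x,E_1)$.

If $E_1=\cO$, then $a-\pi^*\sigma^*a$ lifts to a class $b$ as in
Claim~\ref{main.cl}, and we are done. Otherwise put $W':=\sigma^*F$. The
pullback of the extension along $\pi^*W'\to\pi^*W_1$ has a tautological
splitting along $\sigma$, and so defines a class $b$ as in the claim.
Let $P\subseteq W'_x$ be the inverse image of $\ell$. It is an extension
of $\ell$ by $E_{1,\sigma(x)}$. On the latter subspace $b$ is, up to
sign, the boundary map, which is injective because $H^0(C_x,E_1)=0$.
Hence $b$ is injective on $P$, and every line in $P$ has degree at most
$O(\log h(x))$. By (\ref{siegel.e}) the same bound holds for
$\adeg P=\adeg\ell+O(1)$.
\end{proof}

\subsection{Unitary factors of the direct image}

\begin{theorem}\label{direct.t}
Let $E$ be a bundle of Fujita type on $X$ with logarithmic slopes. Let
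$V$ be an irreducible unitary flat bundle on $S$ whose restriction to a
dense open set is a direct factor of
$R^1\pi_*(E\otimes\Omega^\bullet_{X/S})$. Then $V$ is of Fujita type and
has logarithmic slopes.
\end{theorem}

\begin{proof}
By the global invariant cycle theorem with unitary coefficients
\cite{de71,ti}, the inclusion of $V$ comes from a class in the first
cohomology of $X_\bC$ with coefficients in the local system of
$E\otimes\pi^*V^\vee$. One of the two Hodge components of this class is
nonzero on the general fibre. Complex conjugation exchanges the two
types and replaces $E$ and $V$ by their duals, which affects neither the
hypothesis nor the conclusion. So we may assume that there is a form
$$\omega\in H^0(X,\Omega^1_X\otimes E\otimes\pi^*V^\vee)$$
which is nonzero on the general fibre, and we may take it to be defined
over $\Qb$. After an alteration, multiply a nonzero component of
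$\omega$ by the form which Definition~\ref{fuj.d} provides for the
corresponding factor of $E$. The product shows that $V$ is of Fujita
type.

By (\ref{dual.e}), it remains to bound the slopes of $V^\vee$. By
noetherian induction, it suffices to do this on a dense open subset of
each subvariety $T$ of $S$. Let $X_i\to T'$ be the families of curves
given by Lemma~\ref{limit.l} for the form $\omega$. After a base change,
we may assume that their general fibres are connected. A nonzero
antiholomorphic form on a curve has a nonzero Dolbeault class. Hence the
class of $\overline\omega$ in $H^1(X_\bC,E^\vee\otimes\pi^*V)$ defines,
for general $t\in T'$, an injection
$$V^\vee_t\otimes\bC\longrightarrow\bigoplus_iH^1(X_{i,t},E^\vee)\otimes\bC .$$
Let $(a_j)$ be a basis of $H^1(X,E^\vee\otimes\pi^*V)$ over $\Qb$. Every
line in $V_t^\vee$ then has nonzero image under some $a_j$ on some
$X_{i,t}$. The pullback of $E^\vee$ to $X_i$ is of Fujita type and has
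logarithmic slopes, so Proposition~\ref{generic.p} bounds the degree of
this line by $O(\log h(t))$. By (\ref{siegel.e}), applied to the maximal
destabilizing sublattice, the same bound holds for $\mumax(V_t^\vee)$.
\end{proof}

\section{Applications and examples}\label{appl.s}
\subsection{A criterion for finite monodromy}

Recall that a bundle of degree zero on a curve in characteristic $p$ is
nef if and only if it is strongly semistable.

\begin{theorem}\label{finite.t}
Let $V$ be a geometric unitary bundle on a smooth projective curve $C$,
such that $\mumax(V_x)=o(\sqrt{h(x)})$ as $h(x)\to\infty$. Let $\Sigma$
be a set of primes outside which all reductions of $V$ are strongly
semistable. Assume either that $\Sigma$ is finite, or that $V$ is of
Fujita type and $\sum_{p\in\Sigma}(\log p)/p<\infty$. Then $V$ has
finite monodromy.
\end{theorem}

\begin{proof}
Suppose that the monodromy is infinite. After passing to a finite cover
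and a direct factor, we may assume that the algebraic monodromy group is
connected, semisimple and nontrivial, that $V$ is irreducible, and that
Proposition~\ref{ht.p} applies. Then $V$ has rank $r\ge2$ and trivial
determinant, and it is stable on every finite cover of $C$. Add the
finitely many exceptional primes to $\Sigma$, and fix a prime
$q\in\Sigma$. In both cases $\Delta:=\sum_{p\in\Sigma}d_p$ is finite.
Fix a point $x$ of $C$ and a line $\ell\subseteq V_x$.

Let $k\ge1$. By Proposition~\ref{ht.p} and Remark~\ref{models.r}, there
are a finite cover $C_k\to C$ and a model $\cV$ of $V$ on a regular
model of $C_k$, which is free modulo $q^k$ and is the pullback of the
fixed model away from $q$. Let $\sigma$ be a point of $C_k$ above $x$,
and let $D$ be its closure, a section. The reduction of $\ell$ at $D$
extends to a constant line subbundle of $\cV/q^k\cV\cong q^{-k}\cV/\cV$.
Let $\cV'\subseteq q^{-k}\cV$ be the inverse image of this subbundle.
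Then $\cV'$ is locally free, and its reduction modulo $q$ is an
extension of free sheaves, hence nef. In passing from $\cV$ to $\cV'$,
the degree of $\ell$ and the degree of the whole fibre at $\sigma$ both
increase by $k\log q$. Thus, with the norms of $\cV'$,
\begin{equation}\label{gain.e}
\adeg\ell-\mu(\cV'_\sigma)\ \ge\ (1-1/r)\,k\log q-O(1),
\end{equation}
where the constant does not depend on $k$.

We shall bound the left side independently of $k$. For rational
$\epsilon>0$, let $\cQ_\epsilon$ be the flat model of $V|_{C_k}$
obtained from $\cV'$ by using Proposition~\ref{ht.p}(1) at a finite set
of primes of $\Sigma\setminus\{q\}$. If $\Sigma$ is finite we use all of
them. Otherwise we use the exceptional ones and those with
$p\le c/\epsilon$. Then $\cQ_\epsilon\otimes\cA^\epsilon$ is nef on all
closed fibres, where $\cA$ is pulled back from an arithmetically ample
line bundle on the model of $C$. The total distance between
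$\cQ_\epsilon$ and $\cV'$ is at most $\Delta$. By the hypothesis on the
slopes and (\ref{dual.e}), Proposition~\ref{zhang.p} applies, for fixed
$k$, with $M=o(1/\epsilon)$. It follows that
\begin{equation}\label{zero.e}
c(\cQ_\epsilon)\longrightarrow0\qquad\mbox{as }\epsilon\to0 .
\end{equation}

The inclusion of $\ell$ in $\cV'|_D$ has a boundary
$e\in H^1(\cV'(-D)\otimes\ell^{-1})$. This class is nonzero on $C_k$,
because $H^0(C_k,V)=0$. After shrinking the lattice of $\ell$, at a cost
of at most $\Delta+1$ in its degree, it defines a class for
$\cQ_\epsilon$. At a complex place, let $u$ be a coordinate at $\sigma$,
and let $v$ be the local horizontal extension of a unit vector of
$\ell$, for the connection of the flat metric. Fix a smooth function
$\chi$ which equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. For
small $t$, the class $e$ is represented by
$$\beta=\bar\partial\chi(t\log|u|)\cdot v .$$
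The integral of $|\beta|^2$ is an absolute constant times $t$, and on
the support of $\beta$ we have $\|1_D\|^{-2t}\le e^4+o(1)$ as $t\to0$.
Hence $B_t\le\gamma't$ for small $t$, with $\gamma'$ absolute. Apply
Proposition~\ref{van.p}. Let $\epsilon$ tend to zero, using
(\ref{zero.e}), and then let $t$ tend to zero. We find that
$$\adeg\ell-\mu(\cV'_\sigma)\le2\Delta+1+2\gamma\gamma' .$$
For large $k$ this contradicts (\ref{gain.e}).
\end{proof}

\begin{remark}
For an arbitrary vector bundle, conditions on the reductions alone do
not force the unitary monodromy to be finite. A line bundle of degree
zero has strongly semistable reductions. Langer \cite[\S12]{la} has
constructed bundles with infinite unitary monodromy whose reductions are
even \'etale trivializable for all large $p$.
\end{remark}

\subsection{Integral solutions}

Let $V$ be a flat bundle on a smooth variety $S$. Choose a point, local
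coordinates and a local basis of $V$, and expand the fundamental
solution matrix which is the identity at that point. Let $\Sigma(V)$ be
the set of primes $p$ such that some coefficient fails to be integral at
some place above $p$. For almost all $p$, we have $p\notin\Sigma(V)$ if
and only if a given model of $V$ is stable, at the places above $p$,
under all the operators $\partial^I/I!$. So up to a finite set,
$\Sigma(V)$ is independent of the choices and can only decrease under
pullback. By Eisenstein's theorem it is finite if $V$ has finite
monodromy. The integral form of the $p$-curvature conjecture asserts the
converse.

The following lemma is standard; compare \cite{ek}.

\begin{lemma}\label{int.l}
Let $V$ be a geometric flat bundle on a smooth curve, and suppose that
infinitely many primes lie outside $\Sigma(V)$. Then $V$ is unitary. Its
pullback to some finite cover extends to the projective model of that
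cover, and has strongly semistable reductions at almost all primes
outside $\Sigma(V)$.
\end{lemma}

\begin{proof}
After passing to a cover, we may assume that the residues are nilpotent.
They then vanish, because the $p$-curvature vanishes for infinitely many
$p$. So we may assume that the curve is projective. Let $V_0$ be the
reduction of $V$ at a place above a large prime outside $\Sigma(V)$, and
let $F$ be the Frobenius endomorphism relative to the residue field. By
iterated Cartier descent, $V_0\cong F^{j*}V_j$, with
$V_j\cong F^*V_{j+1}$ for all $j$. The $V_j$ have degree zero and are
semistable for large $j$, so they fall into finitely many isomorphism
classes. Hence $V_0$ is periodic under $F^*$, and so is strongly
semistable. It follows that the bundle $V$ is semistable. The subbundles
in a nontrivial Hodge filtration of an irreducible variation have
positive total degree, so each factor of $V$ has a single Hodge type.
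\end{proof}

Lemma~\ref{int.l} and Theorem~\ref{finite.t} give the following
statement, which holds in every weight. The ``only if'' part is clear,
since a bundle with finite monodromy has bounded slopes.

\begin{corollary}\label{equiv.c}
Let $V$ be a geometric flat bundle on a smooth projective curve, with
$\Sigma(V)$ finite. Then $V$ has finite monodromy if and only if
$\mumax(V_x)=o(\sqrt{h(x)})$. \qed
\end{corollary}

\begin{definition}
A \emph{unitary tower} over a smooth variety $S$ consists of morphisms
$f_i\colon X_i\to X_{i-1}$ for $1\le i\le n$, with $X_0=S$, and of
irreducible flat bundles $E_i$ on $X_i$, such that:
\begin{enumerate}
\item each $f_i$ is the complement of a relatively \'etale divisor in a
smooth projective family of curves;
\item $E_n$ has finite monodromy, and $E_{i-1}$ is a subquotient of
$R^1f_{i*}(E_i\otimes\Omega^\bullet_{X_i/X_{i-1}})$;
\item $E_1,\dots,E_{n-1}$ are unitary.
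\end{enumerate}
We say that $E_0$ \emph{arises from} the tower.
\end{definition}

\begin{theorem}\label{main.t}
Let $V$ be a flat bundle which arises from a unitary tower.
\begin{enumerate}
\item If $V$ is unitary, then its pullback to an alteration extends to a
bundle of Fujita type with logarithmic slopes on a smooth projective
variety.
\item If $V$ has infinite monodromy, then
$$\sum_{p\in\Sigma(V)}\frac{\log p}{p}=\infty .$$
\end{enumerate}
In particular, the integral form of the $p$-curvature conjecture holds
for $V$.
\end{theorem}

\begin{proof}
The $E_i$ are geometric, being irreducible subquotients of direct images
of geometric bundles. We prove the assertion of (1) for each unitary
$E_i$, by descending induction on $i$. It is clear for $E_n$.

Suppose that it holds for $E_i$ and that $E_{i-1}$ is unitary. After
alterations of $X_i$ and $X_{i-1}$, the morphism $f_i$ extends to a
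morphism $\pi\colon X\to S'$ as in section \ref{direct.s}. We may assume
that $E_i$ extends to a bundle $E$ on $X$ of Fujita type with
logarithmic slopes, that $E_{i-1}$ extends to $S'$, and that the
punctures are given by sections $\sigma_j$ of $\pi$. Pullback to a
finite cover is injective on cohomology. By the residue sequence, each
irreducible factor of the pullback of $E_{i-1}$ is therefore generically
a factor either of $R^1\pi_*(E\otimes\Omega^\bullet_{X/S'})$ or of some
$\sigma_j^*E$. In the first case we apply Theorem~\ref{direct.t}. In the
second we use the stability of both properties under pullback. This
proves (1).

For (2), suppose that the sum converges. Choose a smooth curve in $S$
whose fundamental group maps onto that of $S$. Lemma~\ref{int.l},
applied to this curve, shows that $V$ is unitary. By (1), the pullback
of $V$ to a finite cover of the curve extends to a bundle of Fujita type
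with logarithmic slopes on the projective model. Its reductions are
strongly semistable at almost all primes outside $\Sigma(V)$. By
Theorem~\ref{finite.t} it has finite monodromy, and hence so does $V$.
\end{proof}

\subsection{Double Euler integrals}

Let $F_1,\dots,F_m$ be nonzero polynomials in $x$ and $y$ whose
coefficients are functions on $S$, and let $a_1,\dots,a_m$ be positive
rational numbers. Let $L$ be the connection $d+\sum a_i\,d\log F_i$ on
the complement $X$ of the divisor $\prod F_i=0$ in ${\bf A}^2_S$. Over a
dense open subset of $S$, its relative cohomology $H^2_{dR}(X/S,L)$ is a
flat bundle. It is the differential system satisfied by the integrals
$$\iint F_1^{a_1}\cdots F_m^{a_m}\,R\;dx\,dy,\qquad R\in\cO(X).$$
We make no assumption on the singularities of the curves $F_i=0$, or on
the way in which they move.

\begin{corollary}\label{euler.c}
Suppose that $\sum_ia_i\deg_yF_i\le1$. Let $V$ be an irreducible
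subquotient of $H^2_{dR}(X/S,L)$ such that
$\sum_{p\in\Sigma(V)}(\log p)/p<\infty$. Then $V$ has finite monodromy.
\end{corollary}

\begin{proof}
Shrink $S$, and remove finitely many lines $x=\mathrm{const}$ from each
fibre, so that the projection to the $x$-line becomes a family of
punctured lines. By the Gysin sequence, this loses only subquotients of
$H^2$ which have finite monodromy. The remaining ones occur in the first
cohomology of the punctured $x$-line, with coefficients in a subquotient
$E_1$ of the relative $H^1$ of $L$.

On a punctured $y$-line, the exponents of $L$, reduced to $[0,1)$ and
including the one at infinity, have sum $0$ or $1$. Hence the weight one
part of its $H^1$ has a single Hodge type \cite[\S2]{dm}. The weight two
part has finite monodromy. So every $E_1$ is unitary, and
Theorem~\ref{main.t} applies.
\end{proof}

\begin{remark}
The inequality in Corollary~\ref{euler.c} is not preserved by Galois
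conjugation of the exponents. For the surfaces $z^d=F(x,y)$ with
$\deg F=d$, it singles out one eigenspace of the covering group, and the
conjugate eigenspaces can have all three Hodge types. To treat those as
well, one would need Proposition~\ref{generic.p} with a nonflat Hodge
bundle in place of $E$. Our proof does not give this, because
Proposition~\ref{van.p} relies on $Q$ being stable of degree zero.
\end{remark}

\end{document}
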